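\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsthm,amssymb,amsmath,mathtools}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\V}{\mathsf{V}}

\title{Geodesic flows in random metrics of negative curvature: Long time behaviour and homogenisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a particle moving along the geodesics of a stationary, ergodic, negatively curved random metric on an infinite cover of a closed manifold. The metric is frozen and the motion is deterministic, so the particle meets the same disorder whenever it returns to a region. For a $\mathbb{Z}^d$-cover we prove that, for almost every metric, the geodesic with a uniformly chosen initial direction converges under diffusive scaling to a non-degenerate Brownian motion. The geometry is assumed uniformly bounded, but the disorder need be neither small nor mixing. The result extends to every torsion-free nilpotent deck group, where the limit is a hypoelliptic Brownian motion on a Carnot group. We deduce it from a quenched functional central limit theorem for walks with infinite memory, of the type introduced in \cite{AL}.
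\end{abstract}

\section{Introduction}

The subject of this paper is the following mechanical model of motion in a disordered medium. Let $(M_0,g_0)$ be a closed connected Riemannian manifold of negative sectional curvature, and let $M\to M_0$ be a connected regular cover with infinite deck group $N$. The main example is $N=\mathbb{Z}^d$, when $M$ is a periodic structure which resembles $\mathbb{R}^d$ at large scales. We equip $M$ with a smooth, negatively curved random metric $g$, whose law is invariant and ergodic under $N$. The metric is sampled once. A particle with unit initial velocity $v$ then follows the curve $\gamma=\gamma_v$ given by
\begin{equation}\label{geodesic}
\nabla^g_{\dot\gamma}\dot\gamma=0,\qquad \dot\gamma(0)=v.
\end{equation}
This flow preserves the Liouville measure $m$ on the unit tangent bundle. For a concrete example, fix a bump function $\varphi_0$ and small i.i.d.\ amplitudes $(\omega_x)_{x\in N}$, and take $g=e^{2\varphi}g_0$ with $\varphi(y)=\sum_x\omega_x\varphi_0(x^{-1}y)$.

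When $g=g_0$ and $N=\mathbb{Z}^d$, the displacement is an additive functional of an Anosov flow on a compact manifold, and its convergence to Brownian motion is classical \cite{Sinai,RatnerCLT,DP}. For random $g$ there is no compact quotient, and \eqref{geodesic} is a \emph{deterministic walk in a random environment}. Whether the chaos of such a system produces diffusion, despite its returns to the same environment, is the problem which motivates the programme of Aimino and Liverani \cite{AL}. We resolve it for \eqref{geodesic}, in quenched form and for every $d\geq1$.

\subsection{Nilpotent covers}

We allow $N$ to be any infinite torsion-free nilpotent deck group. Then $N$ is a lattice in a simply connected nilpotent Lie group, which we identify with its Lie algebra $\mathfrak n$ through the exponential map. Write $\mathfrak n=V_1\oplus\dots\oplus V_\ell$, where $V_k$ complements the $(k+1)$th term of the lower central series in the $k$th. Let $\delta_\epsilon$ act on $V_k$ as multiplication by $\epsilon^k$. The rescaled product
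\begin{equation}\label{product}
x*_\epsilon y=\delta_\epsilon(\delta_{1/\epsilon}x\cdot\delta_{1/\epsilon}y)
\end{equation}
is a polynomial in $(\epsilon,x,y)$, and $\mathbb G=(\mathfrak n,*_0)$ is the Carnot group associated with $N$, see \cite{Breuillard}. We fix a basis of $V_1$, and write $q_1,\dots,q_d$ for the corresponding coordinates and $X_1,\dots,X_d$ for the corresponding left-invariant vector fields on $\mathbb G$. Each $q_i$ is a homomorphism on $N$.

Position is measured by any continuous $N$-equivariant map $Q:M\to\mathfrak n$. Such maps exist because $\mathfrak n$ is contractible. For $N=\mathbb{Z}^d$ we simply have $\mathbb G=\mathbb{R}^d$, $\delta_\epsilon x=\epsilon x$ and $X_i=\partial_i$.

\subsection{Probabilistic reformulation of the flow}

We shall represent geodesics as paths in a periodic graph. Let $\mathsf G$ be a strongly connected directed graph of bounded degree on the vertex set $\V=N\times\V_0$, with $\V_0$ finite, which is invariant under left multiplication by $N$. We write $x(\alpha)\in N$ for the first coordinate of a vertex $\alpha$. For an edge $e$ from $e^-$ to $e^+$ we set $\nabla f(e)=f(e^+)-f(e^-)$, and we use $(\cdot,\cdot)$ for the usual $\ell^2$ pairing.

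The environment is a probability space $(\Omega,\mathbb P)$ with an ergodic, measure preserving action of $N$. A random object is \emph{stationary} if it depends measurably and equivariantly on the environment. By a \emph{Gibbs walk} we mean a stationary measure $\mu$ on bi-infinite paths $(\alpha_k)_{k\in\mathbb Z}$ in $\mathsf G$, invariant under the time shift, which satisfies the following for deterministic constants $C<\infty$ and $\theta<1$.
\begin{itemize}
\item (G1) The mass $\pi(\alpha):=\mu(\alpha_0=\alpha)$ lies in $[1/C,C]$ for each vertex $\alpha$.
\item (G2) The conditional law of $\alpha_1$ given the past $w=(\dots,\alpha_{-1},\alpha_0)$ has a stationary version $p(w,\cdot)$ with $p(w,\beta)\geq1/C$ for every edge $\alpha_0\to\beta$. If $w$ and $w'$ agree at the times $-n,\dots,0$, then $p(w,\beta)\leq e^{C\theta^n}p(w',\beta)$.
\item (G3) There is a stationary matrix $W$ indexed by edges, bounded by $C$ and vanishing when $\dist(e,e')>C$, such that for every $f$ and every finitely supported $h$,
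\[
\int h(\alpha_0)\big(f(\alpha_1)-f(\alpha_0)\big)\,\dd\mu=(W\nabla f,\nabla h).
\]
\end{itemize}
Condition (G2) is the weak dependence on the past considered in \cite{AL}. Condition (G3) says that the mean current has a bounded stream function. Reversibility is not assumed.

\subsection{The bounded geometry regime}

Our only assumption on the metric, beyond stationarity and ergodicity, is the following.
\begin{itemize}
\item (B) There is a constant $K$ such that, almost surely, $K^{-1}g_0\leq g\leq Kg_0$, the sectional curvatures of $g$ lie in $[-K,-1/K]$, and the covariant derivative of the curvature tensor of $g$ has norm at most $K$.
\end{itemize}
The constant $K$ may be arbitrarily large. From now on, $c$ and $C$ denote positive deterministic constants which may change from line to line.

\subsection{Main results}

Convergence of processes is always in distribution, for the topology of locally uniform convergence.

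\begin{theorem}\label{main}
Assume (B). There is a deterministic, symmetric, positive definite $d\times d$ matrix $\Sigma$ such that the following holds for almost every $g$. Let $v$ be uniform on the unit sphere at any fixed point of $M$, or have any law absolutely continuous with respect to $m$. Then, as $\epsilon\to0$,
\[
\big(\delta_\epsilon Q(\gamma_v(t/\epsilon^2))\big)_{t\geq0}
\]
converges to the diffusion on $\mathbb G$ started from $0$ with generator $\frac12\sum_{i,j}\Sigma_{ij}X_iX_j$. In particular, for $N=\mathbb Z^d$ the limit is a Brownian motion with covariance $\Sigma$.
\end{theorem}

By Gromov's theorem, every regular cover of polynomial growth is of this form after $M_0$ is replaced by a finite cover and the law of $g$ is split into finitely many ergodic components. Theorem \ref{main} is obtained from the corresponding result for Gibbs walks.

\begin{theorem}\label{gibbs}
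For every Gibbs walk there is a deterministic matrix $b$, with positive definite symmetric part, such that the following holds in almost every environment. Under any probability measure absolutely continuous with respect to $\mu$, the process $(\delta_\epsilon x(\alpha_{\lfloor t/\epsilon^2\rfloor}))_{t\geq0}$ converges to the diffusion on $\mathbb G$ started from $0$ with generator $\sum_{i,j}b_{ij}X_jX_i$.
\end{theorem}

\subsection{Related literature and outline}

The closest earlier work is \cite{AL}. There, certain deterministic walks driven by expanding maps are reduced to walks satisfying a condition like (G2), and the environment seen from the particle is studied. Limit theorems for frozen disorder have relied on some further feature of the model. The walk may never return \cite{SS}, or may have a drift \cite{DK}. The disorder may be confined to a bounded region \cite{DSV}, or the scatterers may be taken to a Boltzmann--Grad limit \cite{LT}. None of these features is present in \eqref{geodesic}.

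For periodic metrics, the iterated invariance principle of \cite{KM} goes beyond the abelian theory, and covers with hyperbolic deck group were recently treated in \cite{AS}. In constant curvature one can compare geodesics with Brownian motion on $M$ \cite{Sullivan}, as is done for random hyperbolic manifolds in \cite{GLLN}. This route is closed in variable curvature, where the two motions can have mutually singular laws at infinity even for periodic metrics \cite{Katok}. We know of no earlier central limit theorem for \eqref{geodesic} with random variable curvature, even for the small i.i.d.\ perturbations above.

For Markov processes, quenched invariance principles under conditions like (G3) appear in \cite{Osada,DeKo}, and unbounded stream functions are treated in \cite{KT}. Periodic walks on nilpotent groups and covers are studied in \cite{Alexopoulos,IKN}. We borrow the regeneration construction of \cite{Lalley,CFF}, the corrector method of stochastic homogenisation \cite{PV,JKO}, and the truncation method of De Giorgi and Stampacchia \cite{Stampacchia}.

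In Section \ref{coding} we show that the geodesic flow is a Gibbs walk. All the metrics in (B) have the same boundary at infinity, so one periodic Markov partition codes them all, and only the measure on paths is random. In Section \ref{regen} we extract a Markov chain whose generator is in divergence form. We homogenise this chain in Section \ref{fclt}, and return to the geodesic flow in Section \ref{application}. The geometric estimates used in Section \ref{coding} are proved in the appendix.

\section{Coding the geodesic flow}\label{coding}

Fix a point $o\in M$. This section establishes the following representation.

\begin{proposition}\label{rep}
Assume (B). There is a Gibbs walk $\mu$, and a stationary rule assigning to each path a $g$-geodesic $\gamma$ in $M$ with marked times $(t_k)_{k\in\mathbb Z}$, defined up to the choice of time origin, such that:
\begin{enumerate}
\item[(i)] shifting the path only relabels the times, and for all $j\leq k$,
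\[
\dist(\gamma(t_k),x(\alpha_k)o)\leq C,\qquad |t_{k+1}-t_k|\leq C,\qquad t_k-t_j\geq c(k-j)-C;
\]
\item[(ii)] if the law of $v$ is absolutely continuous with respect to $m$, then $\gamma_v$ is the geodesic assigned to a random path whose law is absolutely continuous with respect to $\mu$.
\end{enumerate}
\end{proposition}

\subsection{The Liouville current}

Let $\tilde M$ be the universal cover, $\Gamma=\pi_1(M_0)$ and $\Gamma'=\pi_1(M)$. By the Morse lemma \cite{BH}, all metrics satisfying the bounds in (B) define the same boundary $\partial\tilde M$, and each $g$-geodesic in $\tilde M$ is within Hausdorff distance $C$ of the $g_0$-geodesic with the same endpoints. We identify an oriented geodesic of either metric with its pair of endpoints. The Liouville current $\Lambda$ of $g$ is the measure on such pairs defined by $\dd m=\dd\Lambda\,\dd t$. The visual measure $\lambda_y$ is the law of the forward endpoint of a $g$-geodesic leaving $y$ in a uniform direction.

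The next lemma is a uniform form of the familiar local product structure of Liouville measure, for which see \cite{PPS}. It is proved in Appendix \ref{app}.

\begin{lemma}\label{current}
The following hold uniformly over the metrics satisfying the bounds in (B).
\begin{enumerate}
\item[(i)] If $E,F\subset\partial\tilde M$ are fixed disjoint compact sets with non-empty interior, then $\Lambda(E\times F)$ is bounded away from $0$ and $\infty$.
\item[(ii)] Let $E,E',F,F'$ be compact, with $E\cup E'$ disjoint from $F\cup F'$. Suppose that every geodesic from $E\cup E'$ to $F\cup F'$ passes within distance $r$ of each of two given points, which are at distance $L\geq0$ from one another. Then
\[
\Lambda(E\times F)\Lambda(E'\times F')\leq\exp(C_re^{-cL})\,\Lambda(E\times F')\Lambda(E'\times F).
\]
\item[(iii)] The measures $\lambda_y$, $y\in\tilde M$, are mutually absolutely continuous.
\end{enumerate}
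\end{lemma}

\subsection{A periodic Markov section}

The geodesic flow of $(M_0,g_0)$ has Markov families of arbitrarily small size \cite{Bowen,RatnerMP}. Lifted to $\tilde M$, this result reads as follows. There is a locally finite, $\Gamma$-invariant family of disjoint compact cross-sections $R_\alpha$ to the $g_0$-geodesic flow, with finitely many $\Gamma$-orbits, and an invariant relation $\alpha\to\beta$, with these properties.
\begin{itemize}
\item (M1) The geodesics which cross $R_\alpha$ form a product $I^-_\alpha\times I^+_\alpha$ of disjoint compact subsets of $\partial\tilde M$, each of which is the closure of its non-empty interior.
\item (M2) We have $I^+_\alpha=\bigcup_{\beta:\alpha\to\beta}I^+_\beta$ and $I^-_\beta=\bigcup_{\alpha:\alpha\to\beta}I^-_\alpha$. In each union the sets have disjoint interiors.
\item (M3) If $\alpha\to\beta$, every geodesic in $I^-_\alpha\times I^+_\beta$ crosses $R_\beta$ a time between $c$ and $C$ after it crosses $R_\alpha$. If a geodesic meets sections only in their interiors, its successive crossings form a bi-infinite path for the relation $\to$.
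\end{itemize}
Let $\tilde{\mathsf G}$ be the resulting directed graph, and let $\mathsf G=\Gamma'\backslash\tilde{\mathsf G}$. We take the family small enough that $\mathsf G$ has no multiple edges. We also choose, equivariantly, the base point $o_\alpha\in\tilde M$ of a vector in each $R_\alpha$.

To a path in $\tilde{\mathsf G}$ we associate the set of geodesics $[\alpha_j\dots\alpha_k]=I^-_{\alpha_j}\times I^+_{\alpha_k}$. By (M2), (M3) and the Morse lemma, every $g$-geodesic in this set passes within distance $C$ of each of $o_{\alpha_j},\dots,o_{\alpha_k}$, and $\dist(o_{\alpha_j},o_{\alpha_k})\geq c(k-j)-C$. A bi-infinite path thus determines a single $g$-geodesic $\gamma$. We let $\gamma(t_k)$ be its closest point to $o_{\alpha_k}$. After projection to $M$, this gives part (i) of Proposition \ref{rep}.

The bounds in (B) are preserved by deck transformations, so Lemma \ref{current}(i) gives $c\leq\Lambda[\alpha\beta]\leq\Lambda[\alpha]\leq C$ for all edges. By Lemma \ref{current}(ii) there is $\theta<1$ such that, for $n'\geq n\geq0$,
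\begin{equation}\label{ratio}
\left|\log\frac{\Lambda[\alpha_{-n'}\dots\alpha_0\beta]}{\Lambda[\alpha_{-n'}\dots\alpha_0]}-\log\frac{\Lambda[\alpha_{-n}\dots\alpha_0\beta]}{\Lambda[\alpha_{-n}\dots\alpha_0]}\right|\leq C\theta^n.
\end{equation}
Taking $n=0$ shows that all these ratios are at least $c$.

\begin{lemma}\label{null}
$\Lambda$-almost every geodesic meets sections only in their interiors, and the graph $\mathsf G$ is strongly connected.
\end{lemma}

\begin{proof}
Fix $\alpha$, and let $\nu=\Lambda(I^-_\alpha\times\cdot)$, a finite measure on $I^+_\alpha$. Call $I^+_\beta$ a tile of level $n$ if there is a path of length $n$ from $\alpha$ to $\beta$. The tiles of level $n$ cover $I^+_\alpha$ and have disjoint interiors, and their diameters tend to zero as $n\to\infty$. As there are finitely many $\Gamma$-orbits, there is $n_0$ such that the interior of each tile $T$ of level $n$ contains a descendant tile $T'$ of level $n+n_0$. By \eqref{ratio}, $\nu(T')\geq c\,\nu(T)$.

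Sum this over the tiles of level $n$ which meet $\partial I^+_\alpha$. The corresponding sets $T'$ are pairwise disjoint and avoid $\partial I^+_\alpha$, but lie in a neighbourhood of it which shrinks as $n\to\infty$. Their total mass therefore tends to zero, and so $\nu(\partial I^+_\alpha)=0$. The same argument applies to $\partial I^-_\alpha$, which proves the first claim.

Since $\Gamma$ is not nilpotent, $\Gamma'$ is a non-trivial normal subgroup, and its limit set is all of $\partial\tilde M$. The pairs of fixed points of its elements are therefore dense in $\partial\tilde M\times\partial\tilde M$ \cite{Eberlein}. Given $\alpha$ and $\beta$, choose $\sigma\in\Gamma'$ with attracting point in the interior of $I^+_\alpha$ and repelling point in the interior of $I^-_\beta$. For large $n$ we have $\sigma^nI^+_\beta\subset I^+_\alpha$ and $I^-_\alpha\subset\sigma^nI^-_\beta$. Every geodesic in $I^-_\alpha\times\sigma^nI^+_\beta$ then crosses $R_\alpha$, and later crosses $\sigma^nR_\beta$. This set has positive measure, so the first claim and (M3) give a path from $\alpha$ to $\sigma^n\beta$.
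\end{proof}

\begin{proof}[Proof of Proposition \ref{rep}]
By Lemma \ref{null}, almost every geodesic with a marked crossing is coded by exactly one path $(\alpha_k)$, with $\alpha_0$ the marked section. This transports $\Lambda$ to a measure on paths in $\tilde{\mathsf G}$ which gives each cylinder the mass $\Lambda[\alpha_j\dots\alpha_k]$. It is invariant under the shift and under $\Gamma'$, so it descends to a stationary, shift-invariant measure $\mu$ on paths in $\mathsf G$.

For (ii), lift $v$ to $\tilde M$ and mark one crossing by any measurable rule. We have already checked (G1). By \eqref{ratio} the ratios there converge as $n\to\infty$ for every past, and by martingale convergence the limit is a version of $p$. This gives (G2).

It remains to prove (G3). The signed intervals from $t_k$ to $t_{k+1}$ add up to the whole line. Hence, for any continuous, compactly supported function $\psi$ on the unit tangent bundle,
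\[
\int\psi\,\dd m=\int\left(\int_{t_0}^{t_1}\psi(\dot\gamma(t))\,\dd t\right)\dd\mu.
\]
Take an $N$-equivariant smooth partition of unity $(\varphi_\alpha)_{\alpha\in\V}$ on $M$ with compact supports, and write $\bar f=\sum_\alpha f(\alpha)\varphi_\alpha$. The function $\psi(v)=\bar h\,\dd\bar f(v)$ is odd in $v$, so its integral against $m$ vanishes. With $r_k=\bar f(\gamma(t_k))-f(\alpha_k)$, this says that
\[
0=\int\left(h(\alpha_0)\big(f(\alpha_1)-f(\alpha_0)+r_1-r_0\big)+\int_{t_0}^{t_1}\big(\bar h-h(\alpha_0)\big)\,\dd\bar f(\dot\gamma)\,\dd t\right)\dd\mu.
\]
By shift invariance $\int h(\alpha_0)r_0\,\dd\mu=\int h(\alpha_1)r_1\,\dd\mu$. The left hand side of (G3) therefore equals
\[
\int\left(\big(h(\alpha_1)-h(\alpha_0)\big)r_1-\int_{t_0}^{t_1}\big(\bar h-h(\alpha_0)\big)\,\dd\bar f(\dot\gamma)\,\dd t\right)\dd\mu.
\]
The integrand is a bilinear form, with bounded coefficients, in the differences $h(\beta)-h(\alpha_0)$ and $f(\beta')-f(\alpha_0)$, where $\beta$ and $\beta'$ are within distance $C$ of $\alpha_0$. We write each difference as a sum of gradients along an equivariantly chosen path, and integrate using (G1). This produces $W$.
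\end{proof}

\section{Regeneration}\label{regen}

In this section and the next, $\mu$ is an arbitrary Gibbs walk. We first remove its memory.

\begin{proposition}\label{chain}
On an extension of the path space there is a random set of regeneration times with the following property. Conditionally on $(\alpha_k)_{k\leq n}$, the regeneration times from $n$ onwards have i.i.d.\ increments, whose law has an exponential tail and does not depend on the environment. The positions at these times form a Markov chain with a stationary kernel $\Pi$.

Moreover $\pi\Pi=\pi$, and $\Pi(\alpha,\beta)\geq c$ for every edge $\alpha\to\beta$. There is a stationary matrix $A$, with $|A(e,e')|\leq Ce^{-c\dist(e,e')}$, such that for bounded $f$ and finitely supported $h$,
\begin{equation}\label{divform}
(\pi h,f-\Pi f)=(A\nabla f,\nabla h),\qquad (A\nabla h,\nabla h)\geq c\,(\nabla h,\nabla h).
\end{equation}
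\end{proposition}

\begin{proof}
We use the construction of \cite{CFF}. Let $s_0\in(0,1)$ be a lower bound for $p$ on edges, and let $p_0(w,\cdot)$ spread mass $s_0$ equally over the successors of $\alpha_0$. For $n\geq1$, let $p_n(w,\beta)$ be the infimum of $p(w',\beta)$ over the pasts $w'$ which agree with $w$ at the times $-n,\dots,0$. Then $p_n\uparrow p$, and
\[
\sum_\beta p_n(w,\beta)\geq s_n:=\max(s_0,e^{-C\theta^n}),\qquad n\geq1.
\]
Set $p_{-1}=0$. Divide $[0,1)$ into consecutive intervals labelled $\beta$, of lengths $p_n(w,\beta)-p_{n-1}(w,\beta)$, ordered first by $n$ and then by a fixed equivariant ordering of the successors. Let $\Psi(w,u)$ be the label of the interval containing $u$. When $u<s_n$, this label depends on $w$ only through its last $n+1$ vertices.

Given the path, let the $U_k$ be independent and uniform on $\{u:\Psi((\alpha_j)_{j\leq k},u)=\alpha_{k+1}\}$. The joint measure $\hat\mu$ is shift invariant. Conditionally on $(\alpha_j)_{j\leq n}$ and $(U_j)_{j<n}$, the variables $(U_j)_{j\geq n}$ are i.i.d.\ uniform on $[0,1)$. We call $k$ a regeneration time if
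\[
U_{k+j}<s_j\quad\text{for all }j\geq0.
\]
This has probability $\varrho=\prod_js_j>0$.

If $k'$ is a regeneration time, then $k<k'$ is one exactly when $U_{k+j}<s_j$ for $j<k'-k$. Hence the blocks of the sequence $U$ between successive regeneration times are i.i.d., and independent of what precedes them. The path over a block is a function of its first vertex, the block and the environment. This gives the Markov property, and blocks of length one give $\Pi(\alpha,\beta)\geq p_0\geq c$ on edges.

If the test at time $k$ first fails at index $j$, which has probability at most $1-s_j\leq C\theta^j$, then none of $k,\dots,k+j$ is a regeneration time, and an independent test starts at $k+j+1$. The waiting time for a regeneration is thus a geometric sum of independent variables with exponential tails. It therefore has an exponential tail, and so do the increments. As $\mathsf G$ has polynomial growth, summing over the possible values of $\alpha_{-n}$ also gives
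\[
\hat\mu(\alpha_0=\alpha,\text{ no regeneration in }[-n,0])\leq Ce^{-cn}.
\]
We may therefore list the regeneration times as $\dots<\tau_{-1}<0\leq\tau_0<\tau_1<\cdots$. The first return map to $\{\tau_0=0\}$ preserves $\hat\mu$, and $\hat\mu(\tau_0=0,\alpha_0=\alpha)=\varrho\pi(\alpha)$. Hence $\pi\Pi=\pi$.

Let $e_k$ be the edge from $\alpha_k$ to $\alpha_{k+1}$. Then
\begin{align*}
\varrho\,(\pi h,\Pi f-f)&=\int_{\{\tau_0=0\}}\sum_{0\leq k<\tau_1}h(\alpha_0)\nabla f(e_k)\,\dd\hat\mu\\
&=\int_{\{\tau_0=0\}}\bigg(\sum_{0\leq k<\tau_1}h(\alpha_k)\nabla f(e_k)-\sum_{0\leq j<k<\tau_1}\nabla h(e_j)\nabla f(e_k)\bigg)\dd\hat\mu.
\end{align*}
By Kac's formula the first sum integrates to the left hand side of (G3). The identity in \eqref{divform} thus holds with
\[
\varrho A(e,e')=\int_{\{\tau_0=0\}}\#\{0\leq j<k<\tau_1:e_j=e,\ e_k=e'\}\,\dd\hat\mu-W(e,e').
\]
A block of length $n$ contributes at most $n^2$, and contributes only if $n\geq\dist(e,e')$ and it starts within distance $n$ of $e$. The exponential tail and polynomial growth then give the bound on $A$. Finally, since $\pi\Pi=\pi$,
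\[
(\pi h,h-\Pi h)=\frac12\sum_{\alpha,\beta}\pi(\alpha)\Pi(\alpha,\beta)\big(h(\beta)-h(\alpha)\big)^2\geq c\,(\nabla h,\nabla h).\qedhere
\]
\end{proof}

\begin{corollary}\label{lln}
Let $\psi$ be a bounded stationary function of the path. The time averages of $\psi$ along the shift converge to a deterministic constant, $\mu$-almost everywhere, in almost every environment.
\end{corollary}

\begin{proof}
Write $Y_i=\alpha_{\tau_i}$. The measure $\mathbb P\otimes\hat\mu$ is finite on $\{\tau_0=0,\ x(\alpha_0)=\mathrm{id}\}$, and is preserved by the first return map followed by recentring. Under it, the environment seen from $Y_i$, together with the $\V_0$-coordinate of $Y_i$, is a Markov chain in equilibrium.

A bounded harmonic function of this chain is a stationary field $h$ with $\Pi h=h$. Then $h(Y_i)$ is a bounded martingale with constant second moment, so it is constant. As $\Pi\geq c$ on edges we obtain $\nabla h=0$, and by connectivity and ergodicity $h$ is deterministic. The chain is therefore ergodic, and remains so when the i.i.d.\ blocks which drive it are recorded. We conclude by applying Birkhoff's theorem to $\tau_1$ and to the sum of $\psi$ over one block.
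\end{proof}

\section{Functional central limit theorem}\label{fclt}

For a function $u$ on $\mathbb G$, we write $u_\epsilon(\alpha)=u(\delta_\epsilon x(\alpha))$, and for an edge we set $u_\epsilon(e)=u_\epsilon(e^-)$. Let $\mathcal L_\epsilon=\epsilon^{-2}(\Pi-I)$. Theorem \ref{gibbs} is a consequence of the following uniform convergence of resolvents.

\begin{proposition}\label{resolvent}
There is a deterministic matrix $a$, with positive definite symmetric part, such that $\mathcal L=\sum_{i,j}a_{ij}X_jX_i$ has the following property. Almost surely, for every $u\in C_c^\infty(\mathbb G)$, the functions
\[
w^\epsilon=(1-\mathcal L_\epsilon)^{-1}(u-\mathcal Lu)_\epsilon
\]
satisfy $\sup_\V|w^\epsilon-u_\epsilon|\to0$ as $\epsilon\to0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{gibbs}]
We have $\mathcal L_\epsilon w^\epsilon-(\mathcal Lu)_\epsilon=w^\epsilon-u_\epsilon$, which tends to zero uniformly. The semigroup of $\mathcal L$ is convolution with a law having all moments, and the group law is polynomial. The semigroup therefore preserves the Schwartz space, so $C^\infty_c(\mathbb G)$ is a core for its generator on $C_0(\mathbb G)$.

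The Trotter--Kurtz theorem \cite[Theorems 1.6.5 and 4.2.12]{EK} states that such uniform approximation of $(u,\mathcal Lu)$ on a core implies convergence of the processes. Hence, from every starting vertex, $\delta_\epsilon x(Y_{\lfloor t/\epsilon^2\rfloor})$ converges to the diffusion with generator $\mathcal L$, where $Y$ is the chain with kernel $\Pi$.

Now condition $\mu$ on a cylinder fixing $\alpha_{-n},\dots,\alpha_n$, and apply this to the regeneration times from $n$ onwards. Their increments have mean $1/\varrho$, and the largest of the first $k$ is almost surely $O(\log k)$. By \eqref{product}, the movement between regenerations is negligible. This proves the theorem for the conditioned measure, with $b=\varrho a$. Mixtures of such measures are dense, in total variation, among the probability measures absolutely continuous with respect to $\mu$.
\end{proof}

\subsection{Analysis on the graph}

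Let $D=\sum_kk\dim V_k$, and let $B_R$ be the set of vertices $\alpha$ for which $x(\alpha)$ has word length at most $R$. We need the following standard facts. The word length of $x=x_1+\dots+x_\ell$, with $x_k\in V_k$, is comparable at large scales to $\max_k|x_k|^{1/k}$, and $|B_R|/R^D$ has a positive limit \cite{Breuillard}. The pointwise ergodic theorem holds for averages over these balls \cite{Breuillard,Tessera}. Finally, by \cite{CSC}, every finitely supported $h\geq0$ satisfies
\begin{equation}\label{sobolev}
\sum_\alpha h(\alpha)\leq C\,\#\{h>0\}^{1/D}\sum_e|\nabla h(e)|.
\end{equation}
This passes from $N$ to $\mathsf G$ because each generator is realised by paths of bounded length.

Along an edge, $x(\alpha)$ is multiplied on the right by one of finitely many elements $y$. Since $\delta_\epsilon y=\epsilon y_1+O(\epsilon^2)$, a Taylor expansion in \eqref{product} gives, for $u\in C^\infty_c(\mathbb G)$,
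\begin{equation}\label{taylor}
\nabla_\epsilon u_\epsilon=\sum_i(X_iu)_\epsilon\nabla q_i+O(\epsilon),\qquad\text{where }\nabla_\epsilon=\epsilon^{-1}\nabla.
\end{equation}
All the terms here vanish outside a ball of radius $O(1/\epsilon)$.

For a stationary field $\phi$ on vertices or edges, let $\langle\phi\rangle$ be the expectation of its sum over a set of representatives of the $N$-orbits, and let $\|\phi\|^2=\langle\phi^2\rangle$. Both $A$ and $\nabla$ are bounded in this norm. By stationarity, the adjoint of $\nabla$ is
\[
\nabla^*J(\alpha)=\sum_{e^+=\alpha}J(e)-\sum_{e^-=\alpha}J(e).
\]
The kernel of $\nabla$ consists of the deterministic constants, by connectivity and ergodicity. Consequently,
\begin{equation}\label{range}
\text{if }\|\zeta\|<\infty\text{ and }\langle\zeta\rangle=0,\text{ then }\zeta\text{ is a limit of fields }\nabla^*Z\text{ with }Z\text{ bounded and stationary.}
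\end{equation}

\subsection{The effective generator}

Let $\mathcal H$ be the closure of the set of gradients of bounded stationary fields.

\begin{lemma}\label{corrector}
There are $\phi_i\in\nabla q_i+\mathcal H$ such that $J_i:=A\phi_i$ satisfies $\nabla^*J_i=0$ almost surely. The matrix $a_{ij}=\langle J_i\nabla q_j\rangle/\langle\pi\rangle$ has positive definite symmetric part.
\end{lemma}

\begin{proof}
We first claim that
\begin{equation}\label{coercive}
\langle\phi\,A\phi\rangle\geq c\|\phi\|^2\quad\text{for }\phi\in\operatorname{span}(\nabla q_1,\dots,\nabla q_d)+\mathcal H.
\end{equation}
It suffices to take $\phi=\nabla F$ with $F=\xi\cdot q+f$, where $\xi\in\mathbb R^d$ and $f$ is bounded and stationary. Apply the inequality in \eqref{divform} to the real and imaginary parts of $h=e^{\mathrm{i}sF}\mathbf 1_{B_R}$, and add the results. For edges inside $B_R$,
\[
\overline{\nabla h(e)}\,\nabla h(e')=s^2\phi(e)\phi(e')+O\big(s^3(1+\dist(e,e'))\big).
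\]
The other pairs of edges contribute $o(|B_R|)$, because $|B_{R+r}|/|B_R|\to1$ for each $r$ and $A$ decays exponentially. We take expectations, divide by $s^2|B_R|$, and let $R\to\infty$ and then $s\downarrow0$. This proves \eqref{coercive}.

The Lax--Milgram lemma now gives $\phi_i\in\nabla q_i+\mathcal H$ with $A\phi_i\perp\mathcal H$, which means that $\nabla^*J_i=0$. In particular $\langle\pi\rangle a_{ij}=\langle\phi_jA\phi_i\rangle$. By \eqref{coercive}, $\xi\cdot a\xi>0$ unless $\nabla(\xi\cdot q)\in\mathcal H$. For an element of $\mathcal H$, the sum along a fixed path from a vertex $\alpha$ to a translate $y\alpha$ has expectation zero. For $\nabla(\xi\cdot q)$ this sum is $\xi\cdot q(y)$. Since $q(N)$ spans $\mathbb R^d$, the exceptional case forces $\xi=0$.
\end{proof}

\subsection{Convergence of the resolvents}

We take $a$ from Lemma \ref{corrector}. Fix $u\in C_c^\infty(\mathbb G)$, and allow constants to depend on it. Write $\|h\|_\epsilon^2=\epsilon^D(h,h)$ and $\|h\|_{1,\epsilon}=\|h\|_\epsilon+\|\nabla_\epsilon h\|_\epsilon$, and set
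\[
\mathcal B(f,h)=\epsilon^D(\pi f,h)+\epsilon^D(A\nabla_\epsilon f,\nabla_\epsilon h).
\]
The operator $\Pi$ is a contraction of $\ell^2(\pi)$, so $w^\epsilon\in\ell^2$, and \eqref{divform} extends to $\ell^2$ by continuity. Thus, for $h\in\ell^2$,
\begin{equation}\label{weak}
\mathcal B(w^\epsilon,h)=\epsilon^D\big(\pi(u-\mathcal Lu)_\epsilon,h\big),\qquad\mathcal B(h,h)\geq c\|h\|_{1,\epsilon}^2.
\end{equation}

\begin{lemma}\label{ltwo}
Almost surely, for every $u\in C_c^\infty(\mathbb G)$, we have $\|w^\epsilon-u_\epsilon\|_\epsilon\to0$.
\end{lemma}

\begin{proof}
Fix $\eta>0$. Choose bounded stationary $f_i$ with $\|\nabla q_i+\nabla f_i-\phi_i\|\leq\eta$, and set
\[
v^\epsilon=u_\epsilon+\epsilon\sum_i(X_iu)_\epsilon f_i.
\]
Implied constants in $O(\epsilon)$ may depend on $\eta$. By \eqref{taylor},
\[
\nabla_\epsilon v^\epsilon=\sum_i(X_iu)_\epsilon(\nabla q_i+\nabla f_i)+O(\epsilon),
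\]
with support in a ball of radius $O(1/\epsilon)$. The function $(X_iu)_\epsilon$ is $C\epsilon$-Lipschitz. Commuting it with $A$ therefore creates an error which is $O(\epsilon)$ and decays exponentially away from this ball. The stationary field $A(\nabla q_i+\nabla f_i)-J_i$ has norm at most $C\eta$. Hence, by the ergodic theorem,
\begin{equation}\label{flux}
\limsup_{\epsilon\to0}\Big\|A\nabla_\epsilon v^\epsilon-\sum_i(X_iu)_\epsilon J_i\Big\|_\epsilon\leq C\eta.
\end{equation}

Since $\nabla^*J_i=0$, the field $J_i$ is orthogonal to the gradient of the finitely supported function $(X_iu)_\epsilon h$. By the product rule,
\[
\big((X_iu)_\epsilon J_i,\nabla_\epsilon h\big)=-\sum_eJ_i(e)\,h(e^+)\,\nabla_\epsilon(X_iu)_\epsilon(e).
\]
We expand the last factor using \eqref{taylor}, and combine the result with \eqref{weak} and \eqref{flux}. This gives
\[
\Big|\mathcal B(v^\epsilon-w^\epsilon,h)-\epsilon^D\sum_{i,j}\big(\zeta_{ij},(X_jX_iu)_\epsilon h\big)\Big|\leq(C\eta+o(1))\|h\|_{1,\epsilon},
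\]
uniformly in $h$, where
\[
\zeta_{ij}(\alpha)=a_{ij}\pi(\alpha)-\sum_{e^+=\alpha}J_i(e)\nabla q_j(e).
\]
By the definition of $a$ we have $\langle\zeta_{ij}\rangle=0$. Using \eqref{range}, write $\zeta_{ij}=\nabla^*Z_{ij}+\zeta'_{ij}$ with $Z_{ij}$ bounded and $\|\zeta'_{ij}\|\leq\eta$. After summation by parts, the first term contributes $O(\epsilon)\|h\|_{1,\epsilon}$. By the ergodic theorem, the second contributes at most $(C\eta+o(1))\|h\|_\epsilon$.

Taking $h=v^\epsilon-w^\epsilon$ and using \eqref{weak}, we obtain $\limsup\|v^\epsilon-w^\epsilon\|_{1,\epsilon}\leq C\eta$. Also $\|v^\epsilon-u_\epsilon\|_\epsilon=O(\epsilon)$. We now let $\eta\to0$ along a sequence. The ergodic theorem has been applied to countably many fields, none of which depends on $u$, so one null set serves for all $u$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{resolvent}]
Let $z=w^\epsilon-u_\epsilon$. By \eqref{weak},
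\[
\mathcal B(z,h)=-\epsilon^D\big(\pi(\mathcal Lu)_\epsilon,h\big)-\epsilon^D(A\nabla_\epsilon u_\epsilon,\nabla_\epsilon h),
\]
and both $(\mathcal Lu)_\epsilon$ and $A\nabla_\epsilon u_\epsilon$ are bounded uniformly in $\epsilon$. For $k>0$ we take the finitely supported function $h=(z-k)_+$, and define
\[
n(k)=\epsilon^D\#\{z>k\},\qquad y(k)=\epsilon^D\sum_\alpha h(\alpha),\qquad s(k)=\epsilon^D\sum_e|\nabla_\epsilon h(e)|.
\]
Wherever $h>0$ we have $z\geq h$ and $z-\Pi z\geq h-\Pi h$. Hence $\mathcal B(z,h)\geq\mathcal B(h,h)$, and so $\|\nabla_\epsilon h\|_\epsilon^2\leq C(y+s)$. Moreover $y\leq Cn^{1/D}s$ by \eqref{sobolev}, and $s^2\leq Cn\|\nabla_\epsilon h\|_\epsilon^2$ by the Cauchy--Schwarz inequality. When $n(k)\leq1$, these three bounds give $s\leq Cn$, and then
\[
y(k)\leq Cn(k)^{1+1/D}.
\]

Fix $k_0>0$. By Lemma \ref{ltwo}, $n(k_0)\to0$ as $\epsilon\to0$, so for small $\epsilon$ the last bound holds for all $k\geq k_0$. Since $y'=-n$ almost everywhere, it implies that $(y^{1/(D+1)})'\leq-c$ for as long as $y>0$. Therefore
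\[
\sup z\leq k_0+Cy(k_0)^{1/(D+1)}\leq k_0+Cn(k_0)^{1/D}.
\]
Let $\epsilon\to0$ and then $k_0\to0$. The same argument applies to $-u$.
\end{proof}

\section{Application to the geodesic flow}\label{application}

\begin{proof}[Proof of Theorem \ref{main}]
\underline{Step 1:} Suppose that the law of $v$ is absolutely continuous with respect to $m$, and code $\gamma_v$ as in Proposition \ref{rep}. By Corollary \ref{lln} applied to $t_1-t_0$, the ratio $t_k/k$ converges almost surely to a deterministic constant $\bar t$. This constant is positive by Proposition \ref{rep}(i).

Let $k(t)$ be the first $k\geq0$ with $t_k\geq t$, so that $k(t)/t\to1/\bar t$. For $t\geq t_0$, the point $Q(\gamma_v(t))$ differs from $x(\alpha_{k(t)})$ by right multiplication by an element of a fixed compact set. By \eqref{product}, this difference disappears in the limit. Theorem \ref{gibbs} and a time change therefore give convergence to the diffusion $Z$ with generator
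\[
\bar t^{\,-1}\sum_{i,j}b_{ij}X_jX_i=\frac12\sum_{i,j}\Sigma_{ij}X_iX_j+X_0.
\]
Here $\Sigma=(b+b^{\mathsf T})/\bar t$ is positive definite, and the left-invariant vector field $X_0$ is a combination of the commutators $[X_j,X_i]$.

\underline{Step 2:} We show that $X_0=0$, which is automatic when $N=\mathbb Z^d$. Let $\mathcal F\subset M$ be a bounded fundamental domain for $N$. For $x\in N$, set
\[
\nu_t(x)=\mathbb E\,m\{v:\gamma_v(0)\in\mathcal F,\ \gamma_v(t)\in x\mathcal F\}.
\]
The map $v\mapsto-\dot\gamma_v(t)$ preserves $m$. Together with stationarity, this gives $\nu_t(x)=\nu_t(x^{-1})$. In exponential coordinates, inversion is $x\mapsto-x$, which commutes with $\delta_\epsilon$. Averaging the conclusion of Step 1 over $g$, we see that $Z_t$ and $-Z_t$ have the same law.

Hence $\mathbb Eu(Z_t)=0$ for every odd $u\in C^\infty_c(\mathbb G)$, and the generator applied to $u$ vanishes at $0$. The one-parameter subgroups of $\mathbb G$ are straight lines, so $(\xi\cdot X)^2u(0)=0$ for every $\xi\in\mathbb R^d$. It follows that $X_0u(0)=0$ for every odd $u$, and thus $X_0=0$.

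\underline{Step 3:} Finally, let $v$ be uniform on the unit sphere at a point with lift $y\in\tilde M$. The forward endpoint of the lifted geodesic has law $\lambda_y$. Under Liouville measure on the vectors based in the unit ball about $y$, the law of the forward endpoint is an average of visual measures. By Lemma \ref{current}(iii), it is equivalent to $\lambda_y$. After reweighting, we obtain a vector $v'$ with an absolutely continuous law whose forward endpoint has law $\lambda_y$.

Couple $v$ and $v'$ so that these endpoints agree. By convexity of the distance, $\dist(\gamma_v(t),\gamma_{v'}(t))\leq1$ for all $t\geq0$. The result for $v$ now follows from the result for $v'$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AL} R. Aimino and C. Liverani, \emph{Deterministic walks in random environment}, Ann. Probab., 48 (2020), pp. 2212--2257.
\bibitem{Alexopoulos} G. K. Alexopoulos, \emph{Random walks on discrete groups of polynomial volume growth}, Ann. Probab., 30 (2002), pp. 723--801.
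\bibitem{AS} G. J. Astudillo Hernandez and M. Stadlbauer, \emph{On fluctuations of the drift in hyperbolic groups}, arXiv:2609.18053, 2026.
\bibitem{Bowen} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math., 95 (1973), pp. 429--460.
\bibitem{Breuillard} E. Breuillard, \emph{Geometry of locally compact groups of polynomial growth and shape of large balls}, Groups Geom. Dyn., 8 (2014), pp. 669--732.
\bibitem{BH} M. R. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{CFF} F. Comets, R. Fern\'andez and P. A. Ferrari, \emph{Processes with long memory: regenerative construction and perfect simulation}, Ann. Appl. Probab., 12 (2002), pp. 921--943.
\bibitem{CSC} T. Coulhon and L. Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoamericana, 9 (1993), pp. 293--314.
\bibitem{DP} M. Denker and W. Philipp, \emph{Approximation by Brownian motion for Gibbs measures and flows under a function}, Ergodic Theory Dynam. Systems, 4 (1984), pp. 541--552.
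\bibitem{DeKo} J.-D. Deuschel and H. K\"osters, \emph{The quenched invariance principle for random walks in random environments admitting a bounded cycle representation}, Ann. Inst. Henri Poincar\'e Probab. Stat., 44 (2008), pp. 574--591.
\bibitem{DK} D. Dolgopyat and D. Karagulyan, \emph{Dynamical random walk on the integers with a drift}, Ann. Inst. Henri Poincar\'e Probab. Stat., 59 (2023).
\bibitem{DSV} D. Dolgopyat, D. Sz\'asz and T. Varj\'u, \emph{Limit theorems for locally perturbed planar Lorentz processes}, Duke Math. J., 148 (2009), pp. 459--499.
\bibitem{Eberlein} P. Eberlein, \emph{Geodesic flows on negatively curved manifolds I}, Ann. of Math., 95 (1972), pp. 492--510.
\bibitem{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.
\bibitem{GLLN} I. Gekhtman, N. Lazarovich, A. Levit and A. Nachmias, \emph{Topology and dynamics of unimodular random hyperbolic manifolds}, arXiv:2607.25065, 2026.
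\bibitem{IKN} S. Ishiwata, H. Kawabi and R. Namba, \emph{Central limit theorems for non-symmetric random walks on nilpotent covering graphs: Part I}, Electron. J. Probab., 25 (2020).
\bibitem{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.
\bibitem{Katok} A. Katok, \emph{Four applications of conformal equivalence to geometry and dynamics}, Ergodic Theory Dynam. Systems, 8* (1988), pp. 139--152.
\bibitem{KM} D. Kelly and I. Melbourne, \emph{Smooth approximation of stochastic differential equations}, Ann. Probab., 44 (2016), pp. 479--520.
\bibitem{KT} G. Kozma and B. T\'oth, \emph{Central limit theorem for random walks in doubly stochastic random environment: $\mathcal H_{-1}$ suffices}, Ann. Probab., 45 (2017), pp. 4307--4347.
\bibitem{Lalley} S. P. Lalley, \emph{Regenerative representation for one-dimensional Gibbs states}, Ann. Probab., 14 (1986), pp. 1262--1271.
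\bibitem{LT} C. Lutsko and B. T\'oth, \emph{Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit}, Comm. Math. Phys., 379 (2020), pp. 589--632.
\bibitem{Osada} H. Osada, \emph{Homogenization of diffusion processes with random stationary coefficients}, in Lecture Notes in Math. 1021, Springer, 1983, pp. 507--517.
\bibitem{PV} G. C. Papanicolaou and S. R. S. Varadhan, \emph{Boundary value problems with rapidly oscillating random coefficients}, in Random Fields (Esztergom, 1979), North-Holland, 1981, pp. 835--873.
\bibitem{PPS} F. Paulin, M. Pollicott and B. Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque, 373 (2015).
\bibitem{RatnerCLT} M. Ratner, \emph{The central limit theorem for geodesic flows on $n$-dimensional manifolds of negative curvature}, Israel J. Math., 16 (1973), pp. 181--197.
\bibitem{RatnerMP} M. Ratner, \emph{Markov partitions for Anosov flows on $n$-dimensional manifolds}, Israel J. Math., 15 (1973), pp. 92--114.
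\bibitem{SS} T. Simula and M. Stenlund, \emph{Deterministic walks in quenched random environments of chaotic maps}, J. Phys. A, 42 (2009), 245101.
\bibitem{Sinai} Ya. G. Sinai, \emph{The central limit theorem for geodesic flows on manifolds of constant negative curvature}, Soviet Math. Dokl., 1 (1960), pp. 983--987.
\bibitem{Stampacchia} G. Stampacchia, \emph{Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus}, Ann. Inst. Fourier, 15 (1965), pp. 189--257.
\bibitem{Sullivan} D. Sullivan, \emph{On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, in Ann. of Math. Stud. 97, Princeton University Press, 1981, pp. 465--496.
\bibitem{Tessera} R. Tessera, \emph{Volume of spheres in doubling metric measured spaces and in groups of polynomial growth}, Bull. Soc. Math. France, 135 (2007), pp. 47--64.
\end{thebibliography}

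\appendix
\section{Proofs deferred from Section \ref{coding}}\label{app}

We work in $(\tilde M,g)$, and write $\kappa=K^{-1/2}$. Let $H(v)$ be the trace of the shape operator, at the base point of $v$, of the horosphere centred at the backward endpoint of $v$. We write $\int_x^yH$ for the integral of $H(\dot\gamma)$ along the segment from $x$ to $y$. Let $\Theta(x,y)$ be the Jacobian, at the direction of $y$, of the map from the unit sphere at $x$ to the sphere of radius $\dist(x,y)$ about $x$.

\begin{lemma}\label{jacobian}
There is a bounded, uniformly continuous function $\chi$ on the unit tangent bundle such that, whenever $\dist(x,y)\geq1$ and $v$ is the direction from $x$ to $y$,
\begin{equation}\label{theta}
\log\Theta(x,y)=\int_x^yH+\chi(v)+O(e^{-2\kappa\dist(x,y)}).
\end{equation}
Moreover, if $\dist(z,z')\leq r$ and $\dist(x,z)\geq r+2$, then
\begin{equation}\label{holder}
\Big|\int_x^zH-\int_x^{z'}H\Big|+\Big|\int_z^xH-\int_{z'}^xH\Big|\leq C_r\dist(z,z')^c.
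\end{equation}
\end{lemma}

\begin{proof}
In a parallel frame along a geodesic, the shape operators of spheres and horospheres solve the Riccati equation $S'+S^2+\mathcal R=0$, where $\mathcal R$ is the matrix of the Jacobi operator. By comparison, $S\geq\kappa$, and $S\leq C$ for horospheres and for spheres of radius at least one. For two such solutions, possibly along different geodesics, $\Delta=S_1-S_2$ satisfies $\Delta'=-S_1\Delta-\Delta S_2-(\mathcal R_1-\mathcal R_2)$. Hence, for $s\leq t$,
\begin{equation}\label{riccati}
\|\Delta(t)\|\leq e^{-2\kappa(t-s)}\|\Delta(s)\|+\int_s^te^{-2\kappa(t-u)}\|\mathcal R_1(u)-\mathcal R_2(u)\|\,\dd u.
\end{equation}

Take two unit vectors at distance $\eta\leq1$, and frames at distance $O(\eta)$. The curvature bound implies that at time $u$ the transported frames are at distance at most $C\eta e^{C|u|}$. The bound on the derivative of the curvature then gives
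\[
\|\mathcal R_1(u)-\mathcal R_2(u)\|\leq C\min(1,\eta e^{C|u|}).
\]
By \eqref{riccati} with $s\to-\infty$, the bounded function $H$ is uniformly H\"older continuous. By the Jacobi equation, $\log\Theta(x,\gamma_v(T))$ is bounded and uniformly continuous in $v$ for each fixed $T\geq1$.

The derivative of $\log\Theta(x,\gamma_v(t))$ is the trace of the shape operator of the sphere of radius $t$. By \eqref{riccati} along a single geodesic, it differs from $H(\dot\gamma_v(t))$ by $O(e^{-2\kappa t})$ for $t\geq1$. Therefore $\log\Theta(x,\gamma_v(T))-\int_0^TH(\dot\gamma_v(t))\,\dd t$ converges uniformly as $T\to\infty$, at rate $e^{-2\kappa T}$. Its limit is the function $\chi$ in \eqref{theta}.

For \eqref{holder}, the segments from $x$ to $z$ and to $z'$ differ in length by at most $\dist(z,z')$. By comparison with curvature $-\kappa^2$, their tangent vectors at the same distance from $x$, a distance $s$ before the far end, are within $C_r\dist(z,z')e^{-\kappa s}$ of each other. We integrate the H\"older bound for $H$, in either orientation.
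\end{proof}

\begin{proof}[Proof of Lemma \ref{current}]
(i) By the Morse lemma, all geodesics in $E\times F$ meet a ball which does not depend on $g$. This gives the upper bound. For the lower bound, choose interior points of $E$ and $F$, and let $v$ be tangent to the geodesic joining them and based in this ball. Again by the Morse lemma, there is $T$ independent of $g$ such that any geodesic staying within distance one of $\gamma_v(t)$ for $|t|\leq T$ belongs to $E\times F$. By the curvature bound, this applies to all initial vectors within distance $e^{-CT}$ of $v$. These vectors have Liouville measure bounded below, and a geodesic spends time at most two among them.

(ii) Let $z_1,z_2$ be the two given points, and let $z$ be their midpoint. Parametrise the geodesics meeting the ball $B(z_1,R)$ by their entry and exit points $x,y$, and let $\vartheta_x,\vartheta_y$ be the angles made with the normal at these points. We have $\dd\Lambda=\cos\vartheta_x\,\dd x\,\dd v$ and, for fixed $x$, $\dd v=\Theta(x,y)^{-1}\cos\vartheta_y\,\dd y$. Thus
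\begin{equation}\label{crofton}
\dd\Lambda=\frac{\cos\vartheta_x\cos\vartheta_y}{\Theta(x,y)}\,\dd x\,\dd y.
\end{equation}
Let $E_R$ be the set of entry points of the geodesics in $E\times(F\cup F')$, and let $F_R$ be the set of exit points of those in $(E\cup E')\times F$. Define $E'_R$ and $F'_R$ in the same way.

The geodesics which enter in $E_R$ and leave in $F_R$ include all those in $E\times F$. Conversely, if $x\in E_R$ and $y\in F_R$, then by convexity both points lie within distance $2r$ of a single geodesic in $E\times F$, near its two ends. As $R\to\infty$, the segment $[x,y]$ is therefore uniformly close to that geodesic on any fixed ball. In particular it passes within $r+1$ of $z_1$ and $z_2$, and both cosines in \eqref{crofton} tend to one uniformly. Since $E\times F$ is compact, it follows that
\begin{equation}\label{limit}
\Lambda(E\times F)=\lim_{R\to\infty}\int_{E_R}\int_{F_R}\frac{\dd y\,\dd x}{\Theta(x,y)}.
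\end{equation}
The same holds for the other three products.

Now let $x\in E_R$, $x'\in E'_R$, $y\in F_R$ and $y'\in F'_R$. By comparison with curvature $-\kappa^2$, a segment which passes within $r+1$ of $z_1$ and $z_2$ passes within $C_re^{-cL}$ of $z$. Hence \eqref{holder} gives
\[
\int_x^yH=\int_x^zH+\int_z^yH+O_r(e^{-cL}),
\]
and similarly for the other three segments. The angle at $x$ between the directions to $y$ and $y'$ tends to zero uniformly as $R\to\infty$, as does the angle at $x'$. On substituting in \eqref{theta}, the integrals through $z$ cancel exactly, and the terms in $\chi$ cancel in the limit. We obtain
\[
\frac1{\Theta(x,y)\Theta(x',y')}\leq\frac{\exp(C_re^{-cL}+o(1))}{\Theta(x,y')\Theta(x',y)}.
\]
Integrating over the four points and using \eqref{limit} proves (ii).

(iii) Let $F\subset\partial\tilde M$ be compact, and let $x,x'\in\tilde M$. Let $F_R$ now be the set in which the rays from $x$ to $F$ meet the sphere of radius $R$ about $x$. Up to normalisation, $\lambda_x(F)=\int_{F_R}\Theta(x,y)^{-1}\dd y$. The directions at $x'$ which point to $F_R$ have measure $(1+o(1))\int_{F_R}\Theta(x',y)^{-1}\dd y$. For large $R$, they lie in any given neighbourhood of the set of directions which point to $F$. By Lemma \ref{jacobian}, the ratio $\Theta(x',y)/\Theta(x,y)$ is bounded in terms of $\dist(x,x')$. Hence $\lambda_x(F)\leq C_{x,x'}\lambda_{x'}(F)$ for every compact $F$, which proves the claim.
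\end{proof}

\end{document}
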